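# Exponential mixing and a prime orbit theorem for three-dimensional Reeb flows with positive entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every smooth Reeb flow with positive topological entropy on a closed 3-manifold, we prove that each ergodic measure of maximal entropy is exponentially mixing. We also prove a prime orbit theorem with an exponentially small relative error. The results apply to the geodesic flow of every closed surface with positive entropy, with no curvature, hyperbolicity or genericity assumption.

## 1. Introduction

Let $\varphi$ be the Reeb flow of a $C^\infty$ contact form $\alpha$ on a closed 3-manifold $M$. Assume throughout that $h=h_{\rm top}(\varphi)>0$. The main examples are geodesic flows of Riemannian and Finsler surfaces.

Measures of maximal entropy (MMEs) exist [Ne]. There are finitely many ergodic ones $\mu_1,\dots,\mu_k$ [Za, BLY], and each is Bernoulli [LLS]. Lima, Obata and Poletti [LOP] proved that $k=1$ for transitive geodesic flows on orientable surfaces.

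**Previous quantitative results.**

- For Anosov flows, exponential mixing is due to Dolgopyat [Do], Liverani [Li] and, for all smooth mixing flows in dimension three, Tsujii and Zhang [TZ]. Pollicott and Sharp [PS] obtained an exponential error term for closed geodesics on negatively curved surfaces.
- Without uniform hyperbolicity, Li and Liu [LL] proved superpolynomial mixing for an open and dense set of three-dimensional flows with positive entropy.
- For closed orbits, the general result is a lower bound $ce^{hT}/T$ [LS, BCLLY]. The asymptotic $e^{hT}/hT$, without error term, is known in rank one nonpositive curvature [Ri] and for surfaces without conjugate points [CKW2].
- For surface *diffeomorphisms*, exponential mixing is due to Buzzi, Crovisier and Sarig [BCS2]. Counting with exponential error is due to Liao and Tong [LT], who announce analogues for flows.

Flows need an additional mechanism, since a mixing uniformly hyperbolic flow need not mix exponentially [Ru]. The non-uniformly hyperbolic case is raised as a problem in [BCL, §1.1].

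**New results.**

**Theorem A.** *Let $\mu$ be an ergodic MME and $0<\beta\le1$. There are $C,c>0$ such that, for all $F,G\in C^\beta(M)$ and $t\ge0$,*
$$\Big|\int (F\circ\varphi^t)\,G\,d\mu-\int F\,d\mu\int G\,d\mu\Big|\le Ce^{-ct}\|F\|_{C^\beta}\|G\|_{C^\beta}.$$

Closed orbits $\gamma$ are always primitive. Write $|\gamma|$ for the period, $P_\gamma$ for the linearized Poincaré map, and $\chi(\gamma)\ge0$ for the top Lyapunov exponent. Degenerate orbits can come in continuous families, so a count must exclude them in some way. Put $\operatorname{li}(x)=\int_2^x du/\log u$.

**Theorem B.** *Let $\mathcal F$ be either of the families*
$$\mathcal H_\chi=\{\gamma:\chi(\gamma)>\chi\}\quad(0<\chi<h),\qquad \mathcal N_K=\{\gamma:|\det(I-P_\gamma)|\ge e^{-K|\gamma|}\}\quad(K>0).$$
*Then, for some $c>0$,*
$$\#\{\gamma\in\mathcal F:|\gamma|\le T\}=k\operatorname{li}(e^{hT})+O(e^{(h-c)T}).$$

**Corollary C.** *Let $S$ be a closed orientable $C^\infty$ Riemannian surface.*

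1. *If its geodesic flow is transitive with positive entropy, then the unique MME is exponentially mixing and Theorem B holds with $k=1$.*
2. *If $S$ has genus at least two and no conjugate points, then the unique MME is exponentially mixing. The number of primitive oriented free homotopy classes of length at most $T$ is $\operatorname{li}(e^{hT})+O(e^{(h-c)T})$.*

To my knowledge these statements are new even for nonpositively curved surfaces.

**Method.** Section 3 shows, by Yomdin theory, that most closed orbits spend most of their time in a fixed Pesin block. It builds on the neutral blocks of [BCS1] and the periodic expansiveness of [Bu], which are also used in [LT]. Section 4 deduces a coding by a countable full shift with exponential tails.

Section 5 estimates the temporal distance from both sides, *uniformly over all words*, however long their excursions from the Pesin block. It starts from the relation between temporal distance and symplectic area, as in [Li]. Section 6 runs Dolgopyat's argument in an ultrametric, as in [St], and replaces the doubling property of the measure by a stopping-time estimate. Section 7 concludes.

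The letters $C,c$ denote positive constants that may change from line to line.

## 2. The coding

Let $X$ be the Reeb field and $\xi=\ker\alpha$. Fix a metric in which $X$ is a unit normal to $\xi$ and $d\alpha$ is the area form of $\xi$. Fix $\Lambda$ with $\|D\varphi^t\|\le e^{\Lambda|t|}$. Put $\chi_0=h/2$ and $\mathcal H=\mathcal H_{\chi_0}$.

If the orbit of $z$ carries an invariant splitting $\xi=E^s\oplus E^u$, set
$$\mathsf K(z)=\frac1{\sin\angle(E^s_z,E^u_z)}\Big(\int_0^\infty e^{2\chi_0t}\big(\|D\varphi^t|E^s_z\|^2+\|D\varphi^{-t}|E^u_z\|^2\big)\,dt\Big)^{1/2}.$$
The two norms are at most $C\mathsf K(z)e^{-\chi_0t}$, and the angle is at least $c/\mathsf K(z)$. Given $\varepsilon>0$, the *Pesin blocks* are
$$\mathsf P_\ell=\{z:\mathsf K(\varphi^tz)\le\ell e^{\varepsilon|t|}\text{ for all }t\in\mathbb R\}.$$

For a countable Markov shift $\Sigma$, let $\Sigma^\#$ be the set of sequences in which some symbol repeats infinitely often in the future and some symbol does so in the past. A subscript $r$ denotes suspension with roof $r$.

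**Theorem 2.1** (Buzzi–Crovisier–Lima [BCL]). *There are $\theta,\rho\in(0,1)$ such that the following holds for arbitrarily small $\varepsilon$. There are a locally compact Markov shift $(\Sigma,\sigma)$, a roof $r:\Sigma\to[\rho,\rho^{-1}]$ and a map $\pi:\Sigma\to M$ with $\pi(\sigma x)=\varphi^{r(x)}\pi x$ such that, writing $\pi_r(x,t)=\varphi^t\pi x$:*

- **(C1)** *If $x_n=y_n$ for $|n|\le N$, then $d(\pi x,\pi y)+|r(x)-r(y)|\le C\theta^N$. If $\pi y=\varphi^\tau\pi x$ with $|\tau|<\rho$, then $\tau=0$.*
- **(C2)** *The map $\pi_r$ is finite-to-one on $\Sigma_r^\#$. The set $\pi_r(\Sigma_r^\#)$ has full measure for every ergodic measure with exponent greater than $\chi_0$. On this set, $\pi_r$ has a measurable right inverse $\iota$ commuting with the flows.*
- **(C3)** *For each symbol $a$, the set $\pi([a]\cap\Sigma^\#)$ lies in some $\mathsf P_\ell$. Each $\mathsf P_\ell$ meets this set for only finitely many $a$.*

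The detailed coding theorem is in [BCL, §9.1]. There $\pi$ takes values in a fixed finite union of disjoint transverse discs, and $\iota$ is the itinerary map of the Markov partition. Two points above are read from the construction.

First, $\theta$ is a fixed power of the contraction rate of the graph transforms [BCL, §4]. That rate depends on $\chi_0$ and the discs, which are chosen before $\varepsilon$.

Second, (C3) is the inverse theorem together with the discreteness of the charts [BCL, §§5–7]. After renaming $\varepsilon$, their parameter $q(z)$ is comparable to a negative power of $\sup_te^{-\varepsilon|t|}\mathsf K(\varphi^tz)$. It is also comparable to the size of any chart coding $z$ in a regular sequence. Only finitely many charts exceed a given size, and each chart is refined into finitely many symbols.

By (C2), an invariant probability on $\Sigma_r$ has the same entropy as its projection. Call it *maximal* if this entropy is $h$. An irreducible component carries at most one maximal measure, and that measure has full support in the component [BS, LS].

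By Ruelle's inequality each $\mu_i$ has exponent at least $h$. Thus $\hat\mu_i=\iota_*\mu_i$ is defined. It is the maximal measure of an irreducible component $\Sigma_i$, and these components are distinct.

## 3. Most closed orbits stay in a Pesin block

Let $B(x,T,\varrho)=\{y:d(\varphi^tx,\varphi^ty)<\varrho\text{ for }0\le t\le T\}$. We use three terms.

- A family of closed orbits is *tame* if for every $\delta>0$ there is $\varrho>0$ such that, for large $T$, each $B(x,T,\varrho)$ meets at most $e^{\delta T}$ members of period at most $T$.
- A family is *negligible* if it has $O(e^{(h-c)T})$ members of period at most $T$, for some $c>0$.
- A *large sequence* consists of finite sets $\mathcal Q_n$ of closed orbits with periods in $(T_n-1,T_n]$, where $T_n\in\mathbb N$, $T_n\to\infty$ and $\#\mathcal Q_n\ge e^{(h-o(1))T_n}$.

A tame family is negligible if and only if it contains no large sequence.

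### 3.1. Reparametrizations

Let $I=(0,1)^3$ and $\|g\|_m=\max_{1\le j\le m}\sup\|D^jg\|$. A *reparametrization* is a $C^m$ map $\psi:I\to I$ with $\|u\circ\psi\|_m\le\|u\|_m$ for every $C^m$ map $u$. This holds whenever $\|\psi\|_m$ is small enough.

We use the algebraic lemma [Gr, BN]. It says that a semialgebraic subset of a unit cube, of dimension at most three, is a union of images of maps $\psi$ on $I$ with $\|\psi\|_m\le1$. Their number depends only on $m$, the ambient dimension and the complexity of the set.

**Lemma 3.1.** *Let $m\ge2$, $A\ge1$, and let $g:I\to\mathbb R^N$ satisfy $\|D^mg\|\le A$. Let $Z$ be the preimage of a ball of radius $3$, or the set $\{\|Dg\|\le3\}$. Then $Z$ is covered by the images of $C_{m,N}A^{3/m}$ reparametrizations $\psi$ with $\|g\circ\psi\|_m\le1$.*

*Proof.* Cover $I$ by cubes of side $A^{-1/m}$ and rescale them. On each, $g$ is at bounded $C^m$ distance from a polynomial $P$ of degree less than $m$. So $Z$ lies in a semialgebraic set $Z'$ of the form $\{|P-z_0|\le C\}$ or $\{\|DP\|\le C\}$.

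In both cases $P(Z')$ is covered by boundedly many unit cubes. In the second case, this follows by applying the algebraic lemma to $Z'$. Now apply the algebraic lemma to the part of the graph of $P|Z'$ with values in each cube, and subdivide boundedly many times. ∎

Embed $M$ isometrically in $\mathbb R^N$. Given $\delta>0$, choose $m$ large, then an integer $p$ large, then $\varrho$ small. A *$j$-chart* is a map $\psi:I\to M$ with $\|\varphi^{ip}\psi\|_m\le\varrho$ for $0\le i\le j$.

For a $j$-chart, the chain rule shows that $g=\varphi^{(j+1)p}\psi/\varrho$ satisfies $\|D^mg\|\le e^{\Lambda p}+C_{m,p}\varrho\le2e^{\Lambda p}$. Lemma 3.1 therefore gives:

**(Y)** The part of a $j$-chart that $\varphi^{(j+1)p}$ sends into a given ball of radius $3\varrho$ is covered by $e^{\delta p}$ $(j+1)$-charts. So is the part where $\|D(\varphi^{(j+1)p}\psi)\|\le3\varrho$.

**Lemma 3.2.** *Each $\mathcal N_K$, and hence each $\mathcal H_\chi$, is tame.*

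*Proof.* Let $C_0$ be a large constant depending on the flow. It suffices to bound the number $n$ of members that meet $B(x,T,\varrho/C_0)$ and have period at most $T$ and in a given interval $[T_0,T_0+\varrho/C_0]$.

In flow-box coordinates $z=(z',z_3)$ centered at $x$, put
$$\Psi(z)=\varphi^{T_0}(z)-(z',0).$$
An orbit $\gamma$ through a point $y$ of the ball gives the zero $(y',|\gamma|-T_0)\in B(x,T,\varrho/2)$ of $\Psi$. At this zero $|\det D\Psi|=|\det(I-P_\gamma)|\ge e^{-KT}$. Also $\|\Psi\|_2\le e^{CT}$.

By the quantitative inverse function theorem, there is $K'$, depending only on $K$ and the flow, with the following property. For large $T$, these zeros have disjoint neighborhoods in $B(x,T,\varrho)$, each mapped onto the ball of radius $e^{-K'T}$ about $0$.

By (Y), the ball $B(x,T,\varrho)$ is covered by $Ce^{\delta T}$ $\lfloor T/p\rfloor$-charts $\psi$. For small $\varrho$, the maps $g_\psi=e^{K'T}\Psi\circ\psi$ are defined on all of $I$, and $\|g_\psi\|_m\le Ce^{K'T}$. The area formula and Lemma 3.1 give
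$$n\le C\sum_\psi\int_{\{|g_\psi|\le1\}}|\det Dg_\psi|\le Ce^{\delta T+3K'T/m}.$$
We may take $m$ as large as we like. ∎

### 3.2. Times without new expansion

For $x\in M$, define
$$a(s,t)=\log\|D\varphi^{t-s}|\xi_{\varphi^sx}\|,\qquad V(t)=\max\{a(s,s'):s,s'\in p\mathbb Z\cap[0,t]\}.$$
The cocycle preserves area. So $a(s,t)$ is half the distance between the points at times $s,t$ of a Lipschitz path in the hyperbolic plane $SL_2(\mathbb R)/SO(2)$. In particular, $a$ is a Gromov hyperbolic pseudometric.

**Lemma 3.3.** *For each $\eta>0$ there are $L_0\ge p\ge1$ and $c>0$ with the following property. Let $Z_T$ be the set of $x$ for which $\{t\in[0,T]:V(t+L_0)=V(t)\}$ has measure at least $\eta T$. For every $\varrho'>0$, the set $Z_T$ is covered by $O(e^{(h-c)T})$ balls $B(\cdot,T,\varrho')$.*

*Proof.* Take $\delta=\eta h/4$ and $m,p,\varrho$ as in (Y).

Suppose that $V((j+1)p)=V(jp)=V$ at $x$, and that $V=a(s,s')$ with $s,s'\in p\mathbb Z\cap[0,jp]$. Let $w\in\xi_x$ have iterates of norm at most $1$ at times $0,p,\dots,jp$. Decompose its iterate at time $s$ along the singular directions of $D\varphi^{s'-s}$. One component has norm at most $e^{-V}$ at time $s$, and the other has norm at most $e^{-V}$ at time $s'$. Both therefore have norm at most $1$ at time $(j+1)p$.

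Adding the flow direction, we see that every $j$-chart satisfies $\|D(\varphi^{(j+1)p}\psi)\|\le3\varrho$ on $\psi^{-1}(x)$.

Choose $L_1\in p\mathbb N$ so that $e^{\delta L_1}\ge2$ and $M$ is covered by $e^{(h+\delta)L_1}$ balls $B(\cdot,L_1,\varrho)$. Put $L_0=2L_1$. Call a block $[iL_1,(i+1)L_1]$ *neutral* if $V$ is constant on it. A point of $Z_T$ has at least $\eta T/L_1$ neutral blocks in $[0,T+L_0]$.

There are $O(e^{\delta T})$ choices for the set of neutral blocks. Fix one, and cover the corresponding points by charts inductively. By (Y), the number of charts is multiplied by at most $e^{\delta L_1}$ across a neutral block, and by at most $e^{(h+2\delta)L_1}$ across any other block. In total we use $O(e^{((1-\eta)h+3\delta)T})$ charts. Each is covered by boundedly many balls $B(\cdot,T,\varrho')$. ∎

**Proposition 3.4.** *Let $(\mathcal Q_n)$ be a large sequence in a tame family. Let $\nu_n$ be the average of the invariant probabilities on its orbits, and suppose $\nu_n\to\mu$. Then:*

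1. *$\mu$ is an MME.*
2. *For every $\chi<h$ and all large $n$, the set $\mathcal Q_n$ meets $\mathcal H_\chi$.*
3. *$\lim_{\ell\to\infty}\liminf_n\nu_n(\mathsf P_\ell)=1$.*

*Proof.* Take a fine finite partition $\mathcal P$ with $\mu$-null boundary, and iterate it by $\varphi^1$. By tameness, each atom of $\mathcal P^{T_n}$ has $\nu_n$-measure at most $e^{\delta T_n}/\#\mathcal Q_n$. By invariance, for fixed $j$,
$$j^{-1}H_{\nu_n}(\mathcal P^j)\ge T_n^{-1}H_{\nu_n}(\mathcal P^{T_n})\ge h-\delta-o(1).$$
This proves (1). In particular, $\mu$-almost every point has exponent at least $h$.

Fix a small $\eta$ and apply Lemma 3.3. For large $L\ge L_0/\eta$, the open set $U$ defined by
$$\min\{a(-L,0),a(0,L)\}>(h-\eta)L,\qquad a(-L,L)>a(-L,0)+a(0,L)-\eta L$$
has $\mu(U)>1-\eta^2$. So for large $n$, all but a proportion $2\eta$ of the $\gamma\in\mathcal Q_n$ spend a fraction at least $1-\eta$ of their time in $U$ and are disjoint from $Z_{T_n}$.

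Fix such a $\gamma$, of period $T\ge L/\eta$, and any $x\in\gamma$. In the rest of the proof, implied constants depend only on the flow.

*Step 1: $V$ grows at almost full speed.* Suppose that $t\ge L$, $\varphi^tx\in U$ and $V(t+L_0)>V(t)$. This excludes a subset of $[0,T]$ of measure $O(\eta T)$.

There are $0\le s\le t'$ in $p\mathbb Z$ with $t<t'\le t+L_0$ and $a(s,t')=V(t')$. Let $t_\pm$ be the largest element of $p\mathbb Z$ not exceeding $t\pm L$. The four-point inequality gives
$$a(s,t')+a(t_-,t_+)\le\max\{a(s,t_-)+a(t',t_+),\ a(s,t_+)+a(t_-,t')\}+O(1).$$
We have $a(s,t_-)\le a(s,t')$. The definition of $U$ gives $a(t_-,t_+)\ge a(t',t_+)+hL-O(\eta L)$. So the maximum is attained by the second entry, and
$$V(t+L)\ge a(s,t_+)\ge V(t)+a(t,t+L)-O(\eta L).$$

Put $J(s,t)=L^{-1}\int_s^ta(u,u+L)\,du$. Integrating the last inequality gives $V(T+L)\ge J(0,T)-O(\eta T)$.

*Step 2: the exponent of $\gamma$.* By subadditivity, $a(s,t)\le J(s,t)+O(L)$. Step 1 gives $0\le s\le s'\le T$ with $a(s,s')\ge J(0,T)-O(\eta T)$. It follows that $a(0,s)+a(s',T)=O(\eta T)$. Hence
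$$a(0,T)\ge J(0,T)-O(\eta T).$$
This holds for every starting point on $\gamma$, and $J(0,T)$ does not depend on that point.

Let $A_1,A_2$ be the derivatives on $\xi$ along the two halves of $\gamma$. Then $\|A_1A_2\|$ and $\|A_2A_1\|$ are both at least $\|A_1\|\|A_2\|e^{-O(\eta T)}$. Also $\|A_i\|\ge e^{hT/3}$.

Write $A_i/\|A_i\|=u_i\langle v_i,\cdot\rangle+O(e^{-2hT/3})$ with unit vectors $u_i,v_i$. Then $|\langle v_1,u_2\rangle|$ and $|\langle v_2,u_1\rangle|$ are at least $e^{-O(\eta T)}$. So $|\operatorname{tr}A_2A_1|\ge\|A_1\|\|A_2\|e^{-O(\eta T)}$, and
$$\chi(\gamma)\ge J(0,T)/T-O(\eta)\ge h-O(\eta).\tag{3.1}$$
This proves (2).

*Step 3: Pesin constants.* The functions $\log\|D\varphi^L|E^u_{\varphi^tx}\|$ and $-\log\|D\varphi^L|E^s_{\varphi^tx}\|$ are at most $a(t,t+L)$ and have mean $L\chi(\gamma)$. By (3.1), both exceed $3hL/4$ outside a periodic set $W$ of times of density $O(\eta)$.

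By the maximal inequality, all but a proportion $O(\sqrt\eta)$ of the starting points $x\in\gamma$ satisfy $|W\cap[-t,t]|\le\sqrt\eta\,t$ for every $t>0$. For such $x$, all $t\in\mathbb R$ and all $\tau\ge0$,
$$\log\|D\varphi^\tau|E^s_{\varphi^tx}\|\le-\tfrac34h\tau+O\big(\sqrt\eta(|t|+\tau)+L\big).$$
The same bound holds backwards for $E^u$.

At times outside $W$, the angle between $E^s$ and $E^u$ is bounded below in terms of $L$. The logarithm of its sine is Lipschitz in time. Thus $\mathsf K(\varphi^tx)\le\ell e^{O(\sqrt\eta)|t|}$, with $\ell$ depending only on $L$. For small $\eta$ this gives $x\in\mathsf P_\ell$, proving (3). ∎

By (C2), each $\gamma\in\mathcal H$ has lifts to $\Sigma_r^\#$, and they are periodic. By (C3), periodic orbits of $\Sigma_r$ project into $\mathcal H$. Cylinders are compact, so (C3) and Proposition 3.4 give the following.

**Corollary 3.5.** *Take a large sequence in $\mathcal H$ and choose a periodic lift of each orbit. Along a subsequence, the averaged measures on the lifts are tight and converge to a maximal measure.*

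## 4. Reduction to a full shift

Fix $i$ and a nonperiodic $x^*\in\Sigma_i$. Recode $\Sigma$ by blocks of length $2N+1$, so that $x^*_{-N}\dots x^*_N$ becomes a single symbol $*$. The constant in (C1) becomes $\delta=C\theta^N$. The Pesin constant of $*$ does not depend on $N$, and the length of the shortest loop at $*$ tends to infinity with $N$. In the geometric estimates below, constants are independent of $N$, and $N$ is taken large.

Let $A$ be the set of first-return loops at $*$. We call them *letters*. Identify $\Omega=A^{\mathbb Z}$ with a subset of $[*]\cap\Sigma^\#$, and write its elements as $\omega=x.y$, with past $x$ and future $y$. From now on $\sigma$ is the shift of $\Omega$, and $\tilde R$ is the return time of the flow.

The *duration* of a word $w$ with $n$ letters is $T_w=\inf_{[w]}\tilde R_n$, where the subscript denotes a Birkhoff sum. On $[w]$ we have $\tilde R_n=T_w+O(\delta)$.

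If $\omega,\omega'$ have the same future, put $\tau^s(\omega,\omega')=\sum_{n\ge0}(\tilde R\sigma^n\omega'-\tilde R\sigma^n\omega)$. If they have the same past, put $\tau^u(\omega,\omega')=-\sum_{n<0}(\tilde R\sigma^n\omega'-\tilde R\sigma^n\omega)$. By (C1), both are $O(\delta)$, and in the respective cases
$$d(\varphi^t\pi\omega,\varphi^{t+\tau^s}\pi\omega')\le C\delta e^{-\kappa t}\quad(t\ge0),\tag{4.1}$$
$$d(\varphi^t\pi\omega,\varphi^{t+\tau^u}\pi\omega')\le C\delta e^{-\kappa(T_w-t)}\quad(t\le T_w,\ \ \omega,\omega'\in[w]).\tag{4.2}$$
Here $\kappa>0$ depends only on $\theta$ and $\rho$. **We fix $\varepsilon$ small in terms of $\kappa$ and the flow.** Put $f=\varphi^1$.

**Lemma 4.1.** *Fix $\ell$ and let $\delta$ be small. Suppose $p\in\mathsf P_\ell$ and $d(f^np,f^nq)\le C\delta e^{-\kappa n}$ for $n\ge0$. Put $S_n=Df^ne$, where $e\in E^s_p$ is a unit vector. Then, for some $s=O(\delta)$,*
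$$\exp_{f^np}^{-1}(f^nq)=s\big(S_n+O(\delta e^{-\kappa n/2}|S_n|)\big)\qquad(n\ge0).$$
*The same holds for $f^{-1}$ and $E^u$.*

*Proof.* Write the left side as $v_n=s_nS_n+w_n$, with $w_n\in E^u\oplus\mathbb RX$. Then $v_{n+1}=Df\,v_n+O(|v_n|^2)$. At $f^np$, the two projections, the forward iterates on $E^s$, and the backward iterates on $E^u\oplus\mathbb RX$ all have norm at most $Ce^{\varepsilon n}$.

Let $M_n=\sup_{j\ge n}|v_j|$. Solving backwards from infinity gives
$$|w_n|\le C\sum_{j\ge n}e^{2\varepsilon j}|v_j|^2\le C\delta e^{(2\varepsilon-\kappa)n}M_n.$$
Solving forwards gives $|s_jS_j|\le Ce^{\varepsilon n}|s_nS_n|+C\delta M_n$ for $j\ge n$. Hence $M_n\le Ce^{\varepsilon n}|s_nS_n|$.

It follows that $|w_n|\le C\delta e^{-\kappa n/2}|s_nS_n|$ and $|s_{n+1}-s_n|\le C\delta e^{-\kappa n/2}|s_n|$. Take $s=\lim s_n$. ∎

**Bounded distortion.** Suppose $\mathsf K(p),\mathsf K(q)\le K$ and $d=d(p,q)$ is small. Choose a unit vector $e\in\xi_q$ within $Cd$ of $E^s_p$, and a unit vector $e'\in E^s_q$. Then
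$$|d\alpha(e,e')|\le|Df^ne|\,|Df^ne'|\le C(K+de^{Cn})\,Ke^{-\chi_0n}.$$
Choose $n$ with $de^{Cn}\asymp1$. This shows that $E^s_p$ and $E^s_q$ are $CK^2d^c$-close, with $c$ depending only on the flow. The same holds for $E^u$.

Along an orbit coded in $[w]$ we have $\mathsf K\le Ce^{\varepsilon\min(t,T_w-t)}$ for $0\le t\le T_w$. So, by (4.1) and (4.2), the splittings along any two such orbits are
$$C\delta^ce^{-c\min(t,T_w-t)}\text{-close at time }t\in[0,T_w].\tag{4.3}$$
In particular, derivatives along $E^s$ and $E^u$ over corresponding subintervals are uniformly comparable.

For a word $w$ with $n$ letters, define $\lambda_w=\sup_{\omega\in[w]}\|D\varphi^{\tilde R_n(\omega)}|E^s_{\pi\omega}\|$. For all words $v,w$ and letters $a$,
$$\lambda_{vw}\le\lambda_v\lambda_w\le C\lambda_{vw},\qquad ce^{-\Lambda T_w}\le\lambda_w\le Ce^{-\chi_0T_w},\qquad\lambda_a\le\tfrac12.\tag{4.4}$$

**Lemma 4.2.** *The map $\pi$ is injective on the periodic points of $\Omega$.*

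*Proof.* Suppose $\pi(x.y)=\pi(x'.y')=q$, and let $p=\pi(x.y')$. By Lemma 4.1, there are times $\tau,\tau'=O(\delta)$ such that $\exp_p^{-1}\varphi^\tau q$ and $\exp_p^{-1}\varphi^{\tau'}q$ lie in cones of angle $O(\delta)$ about $E^s$ and $E^u$. Their difference lies in such a cone about $\mathbb RX$. So both vectors vanish, and (C1) gives $p=q$. Thus each fiber of $\pi|\Omega$ is the product of a set of pasts and a set of futures.

Suppose the fiber over $q$ contains the periodic point $u^\infty.u^\infty$, and let $y$ be any future in this fiber. Then $\pi(u^\infty.y)=q$. The duration of $u$ is within $O(\delta)$ of a period of $q$, so $\pi(u^\infty.uy)=\varphi^{O(\delta)}q$. By (C1) this point is $q$.

By induction the fiber contains every $u^\infty.u^ny$. It is finite, so $y=u^\infty$. ∎

Consequently, a closed orbit of period at most $T$ has $O(T)$ periodic lifts through $*$. Make the construction above for each $i$, with the same $N$. Let $N_i(T)$ count the primitive periodic orbits of period at most $T$ in the suspension over the $i$-th full shift.

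**Proposition 4.3.** *For some $c>0$,*
$$\sum_{a\in A}e^{-(h-c)T_a}<\infty,\tag{4.5}$$
$$\#\{\gamma\in\mathcal H:|\gamma|\le T\}=\sum_{i=1}^kN_i(T)+O(e^{(h-c)T}).\tag{4.6}$$

*Proof.* We show that three subfamilies of $\mathcal H$ are negligible. In each case we suppose that the family contains a large sequence, and apply Corollary 3.5. Let $O=[*]\times(0,\rho)$. This open set has positive $\hat\mu_i$-measure.

*(a) Orbits with a periodic lift over $\Sigma_i$ that visits $*$ at most once per period.* The limit measure would be $\hat\mu_i$, but it would give $O$ measure zero. Applying this to the orbits $a^\infty$, $a\in A$, and using Lemma 4.2, we obtain (4.5).

*(b) Orbits containing a point with distinct periodic lifts $z$ over $\Sigma_i$ and $z'$ over $\Sigma_j$.* Average the periodic measures of the pairs $(z,z')$ under the product flow. A limit is a joining of $\hat\mu_i$ and $\hat\mu_j$, carried by $\{\pi_rz=\pi_rz'\}$. Almost surely $z=\iota\pi_rz=z'$. So $i=j$ and the joining is diagonal.

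Hence one of the pairs passes through $O\times O$. There its two coordinates coincide, by (C1) and Lemma 4.2. This is a contradiction.

*(c) Orbits with no periodic lift over any $\Sigma_i$.* Choose arbitrary periodic lifts. The limit measure charges some irreducible component $\Sigma'$. This component carries a maximal measure $\hat\mu'$, which projects to some $\mu_i$. One of the lifts contains a symbol of $\Sigma'$, and so lies over $\Sigma'$. Let $z'$ be a point of that lift.

By full support, there are $\hat\mu'$-typical points $z_n'\to z'$. Then $z_n=\iota\pi_rz'_n$ lies over $\Sigma_i$. The sequence $z'$ uses finitely many symbols. By the first half of (C3), the orbit of $\pi_rz_n$ therefore stays in one fixed Pesin block on time intervals exhausting $\mathbb R$. By the second half, $z_n$ uses one fixed finite set of symbols on these intervals.

A subsequence of $(z_n)$ thus converges to a point of $\Sigma_r^\#$ over $\Sigma_i$ that lifts $\pi_rz'$. It is periodic by (C2), a contradiction.

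Outside these three families, each $\gamma\in\mathcal H$ has exactly one periodic lift over $\bigcup_i\Sigma_i$. That lift has period $|\gamma|$ and passes through the corresponding symbol $*$. The exceptional orbits have $O(T)$ lifts each through these symbols. This proves (4.6). ∎

## 5. The temporal distance

For pasts $x,x'$ and futures $y,y'$, put
$$\Delta(x,x';y,y')=\sum_{n\in\mathbb Z}\big[\tilde R\sigma^n(x.y)-\tilde R\sigma^n(x'.y)-\tilde R\sigma^n(x.y')+\tilde R\sigma^n(x'.y')\big].$$
This quantity is $O(\delta)$ and is additive in the pair $(x,x')$. It satisfies $\Delta(x,x';vy,vy')=\Delta(xv,x'v;y,y')$.

**Proposition 5.1.**

1. *For all arguments, $|\Delta(x,x';wy,wy')|\le C\lambda_w$.*
2. *For fixed large $N$, there are pasts $x_1,x_2$, futures $z_1,z_2$ and $c_0>0$ such that $|\Delta(x_1,x_2;wz_1,wz_2)|\ge2c_0\lambda_w$ for every word $w$.*

*Proof.* For nearby points $p,q$, let $\Gamma(p,q)$ be the integral of $\alpha$ along the short geodesic from $p$ to $q$. Put
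$$\mathcal A(p,q,q')=\Gamma(p,q)+\Gamma(q,q')+\Gamma(q',p),\qquad\mathcal D(p,q)=\Gamma(fp,fq)-\Gamma(p,q).$$
The function $\mathcal A$ is smooth and vanishes when two vertices coincide. By Stokes' theorem,
$$\mathcal A(p,\exp_pv,\exp_pv')=\tfrac12d\alpha(v,v')+O\big(|v||v'|(|v|+|v'|)\big).\tag{5.1}$$

Since $f^*\alpha=\alpha$, the number $\mathcal D(p,q)$ is the $d\alpha$-area between two short curves of bounded curvature with the same endpoints. Thus $\mathcal D(p,q)=O(d(p,q)^3)$. As $\mathcal D$ is smooth, for four nearby points
$$|\mathcal D(p,q)-\mathcal D(p',q')|\le C\big(d(p,q)+d(p',q')\big)^2\big(d(p,p')+d(q,q')\big).\tag{5.2}$$

*The quadrilateral.* Write $\Delta=\Delta(x,x';wy,wy')$ and $T=\lfloor T_w\rfloor$. Start at $q_0=\pi(x'.wy)$. Move successively to the orbits of $x.wy$, $x.wy'$, $x'.wy'$ and $x'.wy$, using the time shifts $\tau^s,\tau^u,\tau^s,\tau^u$. This gives points $q_1,\dots,q_4$ with
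$$q_4=\varphi^\Delta q_0.$$
The pairs $(q_0,q_1)$ and $(q_2,q_3)$ satisfy (4.1). The pairs $(q_1,q_2)$ and $(q_3,q_4)$ satisfy (4.2). Write $q_j^m=f^mq_j$.

Along the orbit of $q_1$, take $Df$-orbits of vectors $S_m\in E^s$ and $U_m\in E^u$, normalized by $|S_0|=|U_T|=1$. Define $S'_m,U'_m$ likewise along the orbit of $q_3$. By (4.3), we can choose signs so that corresponding vectors have nearby directions and comparable lengths for $0\le m\le T$.

The numbers $\mathsf w=d\alpha(S_m,U_m)$ and $\mathsf w'=d\alpha(S'_m,U'_m)$ do not depend on $m$. Evaluating them at $m=T$ shows that they have the same sign and have size comparable to $\lambda_w$. The lower bound on angles then gives
$$|S_m||U_m|\le C\lambda_we^{\varepsilon\min(m,T-m)}\qquad(0\le m\le T).\tag{5.3}$$

Apply Lemma 4.1 at $q_1$ and $q_3$, forwards from time $0$ and backwards from time $T$. We obtain $s,u,s',u'=O(\delta)$ such that, up to the relative errors in that lemma:

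- the vectors from $q_1^m$ to $q_0^m$ and $q_2^m$ are $sS_m$ and $uU_m$;
- the vectors from $q_3^m$ to $q_2^m$ and $q_4^m$ are $-s'S'_m$ and $-u'U'_m$.

Put $n=\lfloor T/2\rfloor$ and $\mathcal S=\sum_{j=0}^3\Gamma(q_j^n,q_{j+1}^n)$. We compute $\mathcal S$ in two ways.

*By areas.* We have
$$\mathcal S=\mathcal A(q_0^n,q_1^n,q_2^n)+\mathcal A(q_2^n,q_3^n,q_4^n)+\mathcal A(q_0^n,q_2^n,q_4^n)+\Gamma(q_0^n,q_4^n).$$
The last two terms sum to $(1+O(\delta))\Delta$. In the first two, the error from (5.1) and Lemma 4.1 is $O(|S_n||U_n|e^{-\kappa T/4})$. By (5.3),
$$\mathcal S=(1+O(\delta))\Delta-\tfrac12(su\,\mathsf w+s'u'\,\mathsf w')+O(\lambda_we^{-cT}).$$

*By telescoping.* The two stable sides contribute
$$-\sum_{m\ge n}\big[\mathcal D(q_0^m,q_1^m)-\mathcal D(q_3^m,q_2^m)\big].$$
For $n\le m\le T$, (5.2) and (5.3) bound the $m$-th term by
$$C\delta^2|S_m|^2(|U_m|+|\Delta|)\le C\delta^2e^{-\chi_0m}(e^{\varepsilon m}\lambda_w+|\Delta|).$$
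For $m>T$, the cubic bound gives $C\lambda_w^3e^{-3\chi_0(m-T)}$, because time $T$ is again in a fixed Pesin block. The unstable sides are symmetric. Hence $\mathcal S=O(\lambda_we^{-cT}+\delta^2|\Delta|)$.

Comparing the two computations gives
$$(1+O(\delta))\Delta=\tfrac12(su\,\mathsf w+s'u'\,\mathsf w')+O(\lambda_we^{-cT}).\tag{5.4}$$
This proves (1).

For (2), fix a letter $o$. There are at least two letters, since $h>0$, and $\pi$ has finite fibers on $\Omega$. So we can choose $x,x',y,y'$ with
$$\pi(x.o^\infty)\ne\pi(x'.o^\infty),\qquad\pi(o^\infty.y)\ne\pi(o^\infty.y').$$
Apply (5.4) to the central word $o^Jwo^J$, with $J$ large. By (C1), the distances $d(q_0,q_1)$ and $d(q_1^T,q_2^T)$ are bounded below, independently of $w$ and $J$.

As $J\to\infty$, the two stable sides at time $0$ approach each other, uniformly in $w$. So do the two unstable sides at time $T$. Hence $s,s'$ have the same sign, $u,u'$ have the same sign, and all four are bounded away from zero.

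For a fixed large $J$, (5.4) and (4.4) give $|\Delta|\ge c\lambda_{o^Jwo^J}\ge2c_0\lambda_w$. Take $x_1=xo^J$, $x_2=x'o^J$, $z_1=o^Jy$ and $z_2=o^Jy'$. ∎

Now fix $N$. Give $Y=A^{\mathbb N}$ the ultrametric $\mathsf d(y,y')=\lambda_w$, where $w$ is the longest common prefix of $y$ and $y'$. Fix $\bar x.\bar y\in\Omega$, and put
$$g(x.y)=\tau^u(\bar x.\bar y,\bar x.y)+\tau^s(\bar x.y,x.y),\qquad\Pi(\omega)=\varphi^{g(\omega)}\pi\omega,\qquad R=\tilde R+g\circ\sigma-g.$$
Then $\Pi\circ\sigma=\varphi^R\Pi$ and $R=\tilde R+O(\delta)\ge1$.

Expanding the sums shows that $R$ depends only on the future, and that $R(ay)-R(ay')=\Delta(\bar xa,\bar x;y,y')$. By additivity, for every word $v$ with $n$ letters,
$$R_n(vy)-R_n(vy')=\Delta(\bar xv,\bar x;y,y')=O(\mathsf d(y,y')).\tag{5.5}$$

Let $v_1,v_2$ be the last $n$ letters of $x_1,x_2$, and put $\psi(y)=R_n(v_1y)-R_n(v_2y)$. By Proposition 5.1(1), replacing $x_j$ by $\bar xv_j$ in part (2) changes $\Delta$ by $O(2^{-n}\lambda_w)$. So for all large $n$ and every word $w$,
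$$|\psi(wz_1)-\psi(wz_2)|\ge c_0\lambda_w.\tag{5.6}$$

## 6. The Dolgopyat estimate

The measure $\hat\mu_i$ induces an invariant probability on $\Omega$. Let $\nu$ be its projection to $Y$, and put $\bar R=\int R\,d\nu$. By Abramov's formula, $\nu$ is an equilibrium state of $-hR$, with pressure zero.

By (4.5), (5.5) and the Ruelle–Perron–Frobenius theorem for summable Hölder potentials on full shifts [MU, Ch. 2], $\nu$ is the Gibbs measure. Its normalized transfer operator satisfies
$$L^nf(y)=\sum_{|v|=n}p_v(y)f(vy),\qquad p_v(y)=e^{-hR_n(vy)}\frac{\phi(vy)}{\phi(y)}\asymp\nu[v],\qquad L1=1.$$
Here $|v|$ is the number of letters, and $\phi$ is the limit of the unnormalized iterates of $1$. So, by (5.5), the functions $\log p_v$ are uniformly $\mathsf d$-Lipschitz.

We work with the norm $\|f\|=\|f\|_\infty+\operatorname{Lip}_{\mathsf d}f$. Since $\lambda_w\le2^{-|w|}$, the same theorem gives
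$$\|L^nf-\nu(f)\|_\infty\le Ce^{-cn}\|f\|.\tag{6.1}$$

Put $L_sf=L(e^{-sR}f)$ and $b=\operatorname{Im}s$. By (4.5) and (5.5), $L_s$ is holomorphic in a strip $|\operatorname{Re}s|\le c$, and
$$\|L_s^n\|\le C^n(1+|b|),\qquad\operatorname{Lip}(L_{ib}^nf)\le C(1+|b|)\|f\|_\infty+2^{-n}\operatorname{Lip}f.\tag{6.2}$$
By (6.1) and (6.2), $L$ has a spectral gap in this norm.

**Proposition 6.1.** *For each $b_0\in(0,1]$ there are $C,c>0$ such that $\|L_s^n\|\le C(1+|b|)^Ce^{-cn}$ whenever $|b|\ge b_0$ and $|\operatorname{Re}s|\le c$.*

*Proof.* First let $s=ib$, and put $B=|b|/b_0\ge1$. We choose the following constants in order, all independent of $b$: a large $E$, a small $\eta\le1/E$, a large $n$, a small $\zeta$, a large $m$, and a small $\tau$.

Call a pair $(f,H)$ *admissible* if $H$ is positive and bounded, $|f|\le H$, and, whenever $B\mathsf d(y,y')\le\eta$,
$$|\log H(y)-\log H(y')|\le EB\,\mathsf d(y,y'),\qquad|f(y)-f(y')|\le EB\,\mathsf d(y,y')H(y).$$
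Put $\tilde f=L_{ib}^nf$ and $\tilde H=(L^nH^2)^{1/2}\ge L^nH$. Inverse branches of length $n$ contract $\mathsf d$ by $2^{-n}$. Comparing the sums term by term shows that $(\tilde f,\tilde H)$ is admissible, with $E$ improved to $C(1+2^{-n}E)\le E/2$.

A *stopping word* is a word $w$ with $\lambda_w\le\eta/B$ that has no proper prefix with this property. The cylinders of stopping words partition $Y$. Call a stopping word *good* if its last letter $a$ has $\lambda_a\ge\zeta$. By (4.4), a good word has $B\lambda_w\ge c\zeta\eta$.

*Step 1: cancellation.* We claim that for each good $w$ there is a prefix $u$ of $z_1$ or $z_2$, of length $m$, such that
$$|\tilde f|^2\le(1-\tau)\tilde H^2\quad\text{on }[wu].\tag{6.3}$$

Suppose first that $|f(v_jy)|\le\frac12H(v_jy)$ for some $j\in\{1,2\}$ and some $y\in[w]$. Then, by admissibility, the same inequality holds with $\frac34$ on all of $[w]$.

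Otherwise, consider the phase difference $\Theta(y)$ between the terms $v_1$ and $v_2$ of $\tilde f(y)$. It has a real determination on $[w]$ for which $\Theta+b\psi$ is $C2^{-n}EB$-Lipschitz. For large $n$, (5.5) and (5.6) show that $\Theta$ is $CB$-Lipschitz and
$$\tfrac12c_0b_0B\lambda_w\le|\Theta(wz_1)-\Theta(wz_2)|\le C\eta\le1.$$
So one of these two values is at distance at least $\frac14c_0b_0B\lambda_w$ from $2\pi\mathbb Z$. For large $m$, half of this bound holds on the corresponding cylinder $[wu]$. Since $w$ is good, this bound is at least a positive constant.

For such angles $\Theta$, we have $|te^{i\Theta}+t'|\le t+t'-c'\min(t,t')$ for all $t,t'\ge0$. The right side increases in both variables. Thus, in either case, each $y\in[wu]$ satisfies
$$|\tilde f(y)|\le L^nH(y)-c'p_{v_j}(y)H(v_jy)\quad\text{for some }j\in\{1,2\}.$$
The Cauchy–Schwarz inequality gives $|\tilde f(y)|^2\le(1-c'p_{v_j}(y))\tilde H(y)^2$. This proves (6.3).

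Let $G$ be the union of the chosen cylinders $[wu]$. Two points in the same stopping cylinder, one in $G$ and one outside it, are at distance at least $\lambda_{wu}\ge c''/B$. So for small $\tau$ the pair $(\tilde f,(1-\tau1_G)^{1/2}\tilde H)$ is admissible.

Start with the constant function $H=\|f\|$ and iterate. We obtain sets $G_1,G_2,\dots$ of this form such that
$$\int|L_{ib}^{Kn}f|^2\,d\nu\le\|f\|^2\int\prod_{j=1}^K(1-\tau1_{G_j}\circ\sigma^{jn})\,d\nu.\tag{6.4}$$

*Step 2: cancellation is frequent.* Let $K\ge1+\log B$, and let $y$ have law $\nu$. For $j\le K$, let $t_j$ be the position of the last letter of the stopping word that starts at position $jn$. Then $t_j\le C_1K$, with $C_1$ depending only on $n$ and $\eta$.

Suppose $j<j'$ and $t_j=t_{j'}$, and let $a$ be the letter at that position. Minimality and (4.4) give $2^{j'-j}\le C/\lambda_a$. So a position carrying the letter $a$ serves at most $N(a)=1+\log_2(C/\lambda_a)$ indices. The number of indices whose stopping word is not good is therefore at most
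$$\Xi=\sum_{t\le C_1K}N(y_t)\,1_{\{\lambda_{y_t}<\zeta\}}.$$

By (4.4) and (4.5), $\sum_a\nu[a]e^{c_1N(a)}<\infty$ for some $c_1>0$. Given any initial word, the next letter is $a$ with probability at most $C\nu[a]$. Hence $\int e^{c_1\Xi}d\nu\le e^{c_1K/4}$ if $\zeta$ is small. So, outside an event of probability $e^{-c_1K/4}$, at least $K/2$ indices are good.

Now read $y$ from left to right. Select a position if it equals $t_j$ for a good $j\le K$ and lies at least $m$ places after the previous selection. Outside the exceptional event, at least $c_2K$ positions are selected.

Each selection, and its least index $j$, depends only on the letters already read. Given those letters, the next $m$ letters spell the word $u$ prescribed by $G_j$ with probability at least some $p_0>0$. Conditioning successively, we bound the last integral in (6.4) by
$$e^{-c_1K/4}+(1-\tau p_0)^{\lfloor c_2K\rfloor}.$$
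Therefore $\|L_{ib}^jf\|_{L^1(\nu)}\le CB^Ce^{-cj}\|f\|$ for all $j$.

*Step 3: operator norms.* We have $|L_{ib}^{2j}f|\le L^j|L_{ib}^jf|$. So (6.1) and (6.2) give a bound of the same form for the supremum norm. Applying (6.2) to $j$ further iterates gives it for the full norm.

Finally, use this estimate with $b_0/2$ in place of $b_0$. Apply the two-constants theorem to $s\mapsto L_s^j$ on the left and right half-discs of a small fixed radius centered at $ib$. On the diameter we have the bound just proved, and on the arc we have (6.2). The harmonic measure of the arc, seen from $s$, is $O(|\operatorname{Re}s|)$. This gives the estimate for small $|\operatorname{Re}s|$. ∎

Near $s=0$, perturbation theory gives a simple leading eigenvalue $\mathsf e(s)$ of $L_s$, with $\mathsf e(0)=1$ and $\mathsf e'(0)=-\bar R$. Its spectral projection is $\mathcal P_sf=l_s(f)\phi_s$, where $l_s(\phi_s)=1$, and $\|(1-\mathcal P_s)L_s^n\|\le Ce^{-cn}$.

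Together with Proposition 6.1, this shows that $(1-L_s)^{-1}$ is meromorphic in a strip $|\operatorname{Re}s|\le c$ and grows polynomially in $|b|$. Its only pole is a simple pole at $0$, with residue $\nu(\cdot)/\bar R$.

## 7. Proofs of the main results

We use the following consequence of Laplace inversion and a contour shift. Let $\mathfrak m$ be a locally finite measure on $[0,\infty)$, possibly signed, whose Laplace transform converges absolutely for $\operatorname{Re}s>0$. Suppose the transform extends holomorphically to $|\operatorname{Re}s|\le c$, with bound $K(1+|s|)^q$ for an integer $q$. Then, for $\psi\in C_c^\infty(-2,2)$,
$$\Big|\int\psi(u-t)\,d\mathfrak m(u)\Big|\le CK\|\psi\|_{C^{q+2}}e^{-ct}.\tag{7.1}$$

### Proof of Theorem A

Assume that $F,G$ are real, have norm at most $1$, and $\int G\,d\mu=0$. Let $\mathcal C(t)$ be their correlation. The measure $\mu$ is the image of the suspension measure with roof $R$ under $(\omega,u)\mapsto\varphi^u\Pi\omega$.

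Fix $T$, and put $\tilde F(y,u)=F(\varphi^{T+u}\Pi(\bar x.y))$. By (4.1), the lift of $F\circ\varphi^T$ equals $\tilde F+O(e^{-cT})$.

The conditional expectation of the lift of $G$, given the future, is
$$\bar G(y,u)=\lim_n\sum_{|v|=n}p_v(y)\,G(\varphi^u\Pi(\bar xv.y)).$$
The time shift $g(x.y')-g(x.y)$ differs from $\tau^u(x.y,x.y')$ by $\pm\Delta(x,\bar x;y,y')$. So (4.2), (4.4) and Proposition 5.1(1) give
$$|\bar G(ay,u)-\bar G(ay',u)|\le C\,\mathsf d(y,y')^c\qquad(0\le u\le\sup\nolimits_{[a]}R).$$

For $0<\varrho<1$, define $\tilde G(ay,u)$ by replacing $y$ in $\bar G(ay,u)$ by a fixed representative of its closed $\mathsf d$-ball of radius $\varrho$, and then subtracting the mean. Thus $\tilde G=\bar G+O(\varrho^c)$, and $y\mapsto\tilde G(ay,u)$ is $2/\varrho$-Lipschitz.

Let $\tilde{\mathcal C}$ be the correlation of $\tilde F,\tilde G$ for the suspension semiflow over $Y$. Uniformly in $t\ge0$,
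$$\mathcal C(T+t)=\tilde{\mathcal C}(t)+O(e^{-cT}+\varrho^c).$$

Put $F_s(y)=\int_0^{R(y)}e^{-su}\tilde F(y,u)\,du$ and $G_s(y)=\int_0^{R(y)}e^{su}\tilde G(y,u)\,du$. Splitting according to the number of returns gives
$$\bar R\int_0^\infty e^{-st}\tilde{\mathcal C}(t)\,dt=J_0(s)+\int F_s\,(1-L_s)^{-1}L_sG_s\,d\nu,$$
where $J_0$ is the contribution with no return.

By (4.5), in a narrow strip the function $J_0$ is bounded and holomorphic, $F_s$ is bounded in $L^1(\nu)$, and $\|L_sG_s\|\le C(1+|s|)/\varrho$. The pole at $0$ cancels because $\nu(G_0)=0$. So (7.1) applies with $K=C/\varrho$.

Take $\psi\ge0$ to be a bump function of integral one and width $\varrho$. Since $\mathcal C$ is Hölder continuous in $t$,
$$|\mathcal C(2T)|\le C(\varrho^c+\varrho^{-C}e^{-cT}).$$
Choose $\varrho=e^{-c'T}$ with $c'$ small. ∎

### Proof of Theorem B

By Lemma 3.2 and Proposition 3.4(2), the members of $\mathcal F$ or $\mathcal H$ with exponent at most any given $\chi<h$ form a negligible family. Also, all but finitely many members of $\mathcal H$ lie in $\mathcal N_K$. So $\mathcal F$ and $\mathcal H$ differ by a negligible family. By (4.6), it remains to prove
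$$N_i(T)=\operatorname{li}(e^{hT})+O(e^{(h-c)T}).$$

We use Ruelle's telescoping argument, as in [PS]. Put
$$Z_n(s)=\sum_{|w|=n}e^{-(h+s)R_n(w^\infty)}=\sum_{|w|=n}(L_s^n1_{[w]})(w^\infty).$$
In a narrow strip $|\operatorname{Re}s|\le c$, (4.5) and (5.5) give
$$\sum_{|v|=j}\|L_s^j1_{[v]}\|\le C(1+|s|)\,\|L(e^{cR})\|_\infty^j\le C(1+|s|)(3/2)^j.\tag{7.2}$$

For a bounded operator $Q$ and $0\le j\le n$, put $W_j=\sum_{|v|=j}(QL_s^n1_{[v]})(v^\infty)$. For the empty word, evaluate at any fixed point. If $v'$ is $v$ without its last letter, then $\mathsf d(v^\infty,v'^\infty)\le2^{1-j}$. Summing the differences $W_j-W_{j-1}$ gives
$$|W_n|\le C(1+|s|)\sum_{j=0}^n\|QL_s^{n-j}\|(3/4)^j.$$

Away from $s=0$, take $Q=1$. Proposition 6.1 gives $|Z_n(s)|\le C(1+|s|)^Ce^{-cn}$.

Near $s=0$, the part $Q=1-\mathcal P_s$ contributes $O(e^{-cn})$. For the remaining part, note that $\|\phi_s(w\,\cdot)-\phi_s(w^\infty)\|\le C2^{-n}$. By (7.2),
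$$\sum_{|w|=n}\phi_s(w^\infty)\,l_s(L_s^n1_{[w]})=l_s(L_s^n\phi_s)+O((3/4)^n)=\mathsf e(s)^n+O((3/4)^n).$$

Let $\gamma$ range over the primitive periodic orbits of the suspension. It follows that
$$\sum_\gamma\sum_{j\ge1}|\gamma|e^{-(h+s)j|\gamma|}-\frac1s=-\frac d{ds}\sum_{n\ge1}\frac{Z_n(s)}n-\frac1s$$
extends holomorphically, with polynomial growth, to a strip about the imaginary axis. This function is the Laplace transform of $\sum_{\gamma,j}|\gamma|e^{-hj|\gamma|}\delta_{j|\gamma|}-du$.

Apply (7.1) to smooth upper and lower approximations of $e^{hu}1_{(-1,0]}(u)$ at scale $e^{-c't}$, and sum over $t=T,T-1,\dots$. We obtain
$$\sum_{j|\gamma|\le T}|\gamma|=e^{hT}/h+O(e^{(h-c)T}).$$
The terms with $j\ge2$ contribute $O(Te^{hT/2})$. Partial summation gives the formula for $N_i(T)$. ∎

### Proof of Corollary C

Geodesic flows are Reeb flows. We have $k=1$ in case (1) by [LOP], and $h>0$ and $k=1$ in case (2) by [CKW1]. It remains to count homotopy classes in case (2).

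Choose one closed geodesic in each primitive class. This family is tame, because two closed geodesics with nearly equal periods at most $T$ that meet a small ball $B(x,T,\varrho)$ are freely homotopic.

Without conjugate points, all closed geodesics in a class minimize length. So the energy has only one critical value on that component of the free loop space. By the Palais–Smale condition and the deformation lemma, its critical set is connected.

A hyperbolic closed geodesic is isolated, so it is the only closed geodesic in its class. That class is primitive, since otherwise it would also contain an iterated geodesic. The chosen family therefore contains $\mathcal H$. By Proposition 3.4(2), the two differ by a negligible family, and Theorem B applies. ∎

## References

- [BCL] J. Buzzi, S. Crovisier, Y. Lima, *Symbolic dynamics for large non-uniformly hyperbolic sets of three dimensional flows*, arXiv:2307.14319.
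- [BCLLY] J. Buzzi, S. Crovisier, Y. Lima, C. Luo, D. Yang, *Symbolic dynamics for non-uniformly hyperbolic flows*, arXiv:2608.14095.
- [BCS1] J. Buzzi, S. Crovisier, O. Sarig, *Continuity properties of Lyapunov exponents for surface diffeomorphisms*, Invent. Math. 230 (2022).
- [BCS2] J. Buzzi, S. Crovisier, O. Sarig, *Strong positive recurrence and exponential mixing for diffeomorphisms*, arXiv:2501.07455.
- [BLY] D. Burguet, C. Luo, D. Yang, *Effective SPR property for surface diffeomorphisms and three-dimensional vector fields*, arXiv:2512.03515.
- [BN] G. Binyamini, D. Novikov, *The Yomdin–Gromov algebraic lemma revisited*, Arnold Math. J. 7 (2021).
- [BS] J. Buzzi, O. Sarig, *Uniqueness of equilibrium measures for countable Markov shifts and multidimensional piecewise expanding maps*, Ergodic Theory Dynam. Systems 23 (2003).
- [Bu] D. Burguet, *Periodic expansiveness of smooth surface diffeomorphisms and applications*, J. Eur. Math. Soc. 22 (2020).
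- [CKW1] V. Climenhaga, G. Knieper, K. War, *Uniqueness of the measure of maximal entropy for geodesic flows on certain manifolds without conjugate points*, Adv. Math. 376 (2021).
- [CKW2] V. Climenhaga, G. Knieper, K. War, *Closed geodesics on surfaces without conjugate points*, arXiv:2008.02249.
- [Do] D. Dolgopyat, *On decay of correlations in Anosov flows*, Ann. of Math. 147 (1998).
- [Gr] M. Gromov, *Entropy, homology and semialgebraic geometry*, Astérisque 145–146 (1987).
- [Li] C. Liverani, *On contact Anosov flows*, Ann. of Math. 159 (2004).
- [LL] M. Li, X. Liu, *Thermodynamic formalism for singular flows*, arXiv:2604.26936.
- [LLS] F. Ledrappier, Y. Lima, O. Sarig, *Ergodic properties of equilibrium measures for smooth three dimensional flows*, Comment. Math. Helv. 91 (2016).
- [LOP] Y. Lima, D. Obata, M. Poletti, *Uniqueness of the measure of maximal entropy for geodesic flows on surfaces*, arXiv:2511.22022.
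- [LS] Y. Lima, O. Sarig, *Symbolic dynamics for three-dimensional flows with positive topological entropy*, J. Eur. Math. Soc. 21 (2019).
- [LT] G. Liao, Y. Tong, *Periodic orbit asymptotics and dynamical zeta functions for smooth surface diffeomorphisms*, arXiv:2611.30294.
- [MU] R. D. Mauldin, M. Urbański, *Graph Directed Markov Systems*, Cambridge Univ. Press, 2003.
- [Ne] S. Newhouse, *Continuity properties of entropy*, Ann. of Math. 129 (1989).
- [PS] M. Pollicott, R. Sharp, *Exponential error terms for growth functions on negatively curved surfaces*, Amer. J. Math. 120 (1998).
- [Ri] R. Ricks, *Counting closed geodesics in a compact rank-one locally CAT(0) space*, Ergodic Theory Dynam. Systems 42 (2022).
- [Ru] D. Ruelle, *Flots qui ne mélangent pas exponentiellement*, C. R. Acad. Sci. Paris 296 (1983).
- [St] L. Stoyanov, *Spectra of Ruelle transfer operators for Axiom A flows*, Nonlinearity 24 (2011).
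- [TZ] M. Tsujii, Z. Zhang, *Smooth mixing Anosov flows in dimension three are exponentially mixing*, Ann. of Math. 197 (2023).
- [Za] Y. Zang, *Measures of maximal entropy for $C^\infty$ three-dimensional flows*, preprint, 2025.
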